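\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\oP}{\overline{P}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\title{Comparison geometry for K\"ahler metrics of constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the main difficulty in Donaldson's work \cite{D3} on toric surfaces, which recurs throughout the study of extremal metrics. The equation prescribes only the scalar curvature, so the comparison theorems used for Einstein metrics are unavailable. In \cite{D3} their place is taken by an extra hypothesis, the $M$-condition. We show that a comparison theory does exist, in all dimensions and without symmetry. Every polarised manifold of constant scalar curvature is conformal, outside a divisor and by an explicit factor, to a complete manifold whose Bakry--\'Emery Ricci curvature has a universal lower bound.

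We work with the following objects:
\begin{itemize}
\item a connected K\"ahler manifold $(X,g,\omega)$ of complex dimension $n$, with Ricci form $\rho$ and Riemannian scalar curvature $R$;
\item a real number $k$;
\item a smooth function $H$, on an open subset of $X$, with $i\partial\overline{\partial}H=-\rho-k\omega$.
\end{itemize}
We call $H$ a {\it Ricci potential of level $k$} and always write $h=e^{H/2}$. In holomorphic coordinates $\log\det(g_{i\overline{j}})$ is an example of level $0$. Suppose that $L$ is a Hermitian holomorphic line bundle with curvature form $\omega\in 2\pi c_{1}(L)$ and that $s$ is a holomorphic section of $K_{X}^{-1}\otimes L^{k}$. Then $h=|s|$ gives an example of level $k$, away from the zeros of $s$.

\begin{defn}
A weight of level $k$ on a compact K\"ahler manifold is a continuous function $h\geq 0$, with maximum $1$, such that $2\log h$ is a Ricci potential of level $k$ where $h>0$, and such that locally $h=e^{\phi}\prod_{j}|f_{j}|^{\mu_{j}}$. Here $\phi$ is smooth, the $f_{j}$ are finitely many nonzero holomorphic functions and each $\mu_{j}>2$.
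\end{defn}

Polarised manifolds have many weights. If $s$ and $s'$ are nonzero sections of $K_{X}^{-1}\otimes L^{a}$ and $K_{X}\otimes L^{b}$, then a multiple of $|s|^{4}|s'|^{3}$ is a weight of level $4a+3b$.

For a Riemannian manifold of real dimension $2n$, with a measure $e^{-W}d\Vol$, we put
$$\Ric_{2n+1}=\Ric+\nabla^{2}W-dW\otimes dW.$$
A lower bound on this tensor gives the Laplacian and Bishop--Gromov comparison theorems, with the constants of dimension $2n+1$ \cite{Q}. Our main result is the following.

\begin{thm}
Let $(X,g)$ be a compact K\"ahler manifold of constant scalar curvature $R$, and let $h$ be a weight of level $k$. Let $\Lambda>0$ satisfy $|R|+|k|\leq\Lambda$. There is a constant $C$, depending only on $n$, such that:
\begin{enumerate}
\item $|\nabla\sqrt{h}|^{2}\leq C\Lambda$ on $\{h>0\}$;
\item there is a smooth function $\chi$ on $\{h>0\}$, with $\frac{1}{2}\leq\chi\leq 1$, for which the metric $\tg=\chi h^{-1}g$ and the measure $\chi h^{-1}d\Vol_{g}$ satisfy
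$$\Ric_{2n+1}\geq -C\Lambda\,\tg.$$
\end{enumerate}
The metric $\tg$ is complete.
\end{thm}

Nothing is assumed about the volume, diameter, topology, Sobolev constant or curvature of $X$, and there is no background metric. Thus for fixed $n$ and $\Lambda$ all the spaces $(\{h>0\},\tg)$ form a precompact family in the pointed Gromov--Hausdorff topology. The estimate also holds locally.

\begin{thm}
Let $g$ be a K\"ahler metric of constant scalar curvature and let $B(x_{0},2r)$ be a ball with compact closure. Let $H$ be a Ricci potential of level $k$ near this closure, with $\sup_{B(x_{0},2r)}h=1$. Then statements 1 and 2 of Theorem 1 hold on $B(x_{0},r)$, with $\Lambda=|R|+|k|+r^{-2}$.
\end{thm}

So a one-sided bound on the volume form can play the part of the $M$-condition.

\begin{cor}
Fix $n,M,D,r$. Consider the compact K\"ahler manifolds of dimension $n$, with constant scalar curvature in $[-1,1]$ and diameter at most $D$, such that each ball $B(x,r)$ carries a Ricci potential of level $0$ with $H\leq H(x)+M$. This family is precompact in the Gromov--Hausdorff topology.
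\end{cor}

\begin{cor}
Suppose that a complete K\"ahler manifold of zero scalar curvature has a global Ricci potential of level $0$, with $e^{H}=o(r^{4})$ as the distance $r$ from a base point tends to infinity. Then it is Ricci-flat.
\end{cor}

Corollary 2 is a relative of the Liouville theorem for the quarter-plane in \cite{D3}, but requires no symmetry and no curvature hypothesis. Some growth condition is needed, as the generalised Taub--NUT metrics on $\bC^{2}$ of \cite{D4} show.

We apply these ideas to collapsing. Write $N(r)$ for the least number of balls of radius $r$ which cover $X$.

\begin{thm}
Let $L$ be an ample line bundle on a compact complex manifold $X$, and let $\omega\in 2\pi c_{1}(L)$ have constant scalar curvature. If $K_{X}^{-1}\otimes L^{a}$ has a nonzero holomorphic section, for some integer $a\geq 1$, then
$$\Vol(X)\leq C\,N(r)\,r^{2n}\qquad\mbox{for all }r\leq c\,a^{-1/2},$$
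where $c,C>0$ depend only on $n$.
\end{thm}

In particular, if $a$ is bounded along a sequence of such manifolds, every compact Gromov--Hausdorff limit has box dimension at least $2n$.

In the toric case we can go further. Consider data $(P,\sigma,A)$ as in \cite{D3}, where $P$ is now a simple polytope in $\bR^{n}$. A {\it solution} is a convex function $u$ satisfying the Guillemin boundary conditions and Abreu's equation $u^{ij}_{ij}=-A$. Fix $p_{0}\in P$. The data are {\it uniformly stable} if there is a $\delta>0$ such that
$$L_{A,\sigma}f=\int_{\partial P}f\,d\sigma-\int_{P}Af\,d\mu\ \geq\ \delta\int_{\partial P}f\,d\sigma$$
for all smooth convex $f$ on $\oP$ with $f\geq f(p_{0})=0$. Convergence of data means convergence of the defining functions of the facets, together with $C^{1}$ convergence of the functions $A$ near $\oP$.

\begin{thm}
Let $(P^{(\alpha)},\sigma^{(\alpha)},A^{(\alpha)})$ converge to $(P,\sigma,A)$, and let $u^{(\alpha)}$ be solutions. Suppose that the polytopes $P^{(\alpha)}$, with the Riemannian metrics $u^{(\alpha)}_{ij}$, form a precompact family in the Gromov--Hausdorff topology. Then $(P,\sigma,A)$ is uniformly stable.
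\end{thm}

\begin{cor}
Let $g^{(\alpha)}$ be extremal metrics on a compact toric manifold, whose K\"ahler classes converge to a K\"ahler class. Then either the $g^{(\alpha)}$ converge smoothly, modulo automorphisms, to an extremal metric, or no subsequence has a compact Gromov--Hausdorff limit.
\end{cor}

The $M$-condition implies the hypothesis of Theorem 4, by Lemma 2 of \cite{D3}. The new hypothesis involves only the distance function, and allows {\it a priori} any amount of collapsing in the limit.

Earlier compactness results are of two kinds. Those of Anderson \cite{An}, Tian and Viaclovsky \cite{TV}, Chen and Weber \cite{CW}, and Zhang and Zhou \cite{ZZ1}, \cite{ZZ2} assume a Sobolev inequality or a lower volume bound, and use an integral bound on the curvature. Those which stem from the work of Chen and Cheng \cite{CC}, such as \cite{FL}, compare the volume form with that of a background metric.

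Our proof combines two known ingredients. The first is the cancellation in the Bochner formula for $e^{F/2}|\nabla F|^{2}$, where $F$ is the logarithm of the volume ratio. This was found by Chen and Cheng \cite{CC}, and there are earlier inequalities of a similar kind for Abreu's equation (see \cite{CLS}). The second is the formula for Bakry--\'Emery curvature under a time change, due to Sturm \cite{St}. Carron, Mondello and Tewodrose \cite{CMT} used it to convert Kato bounds on the Ricci curvature into pointwise bounds. We observe that for a Ricci potential the Chen--Cheng formula has no background terms, and that their quantity is itself a suitable time change. These calculations occupy Section 2. Theorems 1, 2 and 3 are proved in Section 3, and Theorem 4 in Section 4.

Two natural questions are not answered here. We do not prove an analogue of Theorem 4 for non-toric manifolds, and we do not know whether a diameter bound alone would suffice in Theorem 4. The obstacle in each case is that Theorem 1 says little about $g$ at points where all the weights are small.

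\section{Differential inequalities}

In this section $H\leq 0$ is a Ricci potential of level $k$, and $|R|+|k|\leq\Lambda$. We use the Riemannian Laplacian and norms. The constants $c,C>0$ depend only on $n$.

\subsection{The Bochner formula}

Here $R$ need not be constant. For a symmetric $2$-tensor $T$, let $T^{+}$ and $T^{-}$ be its $J$-invariant and $J$-anti-invariant parts. The equation for $H$ says that
\begin{equation}\label{eq:pot}
(\nabla^{2}H)^{+}=-\Ric-kg,\qquad\mbox{so}\qquad\Delta H=-R-2nk.
\end{equation}
Define
$$v=h|\nabla H|^{2}=16|\nabla\sqrt{h}|^{2},\qquad B=\nabla^{2}H+\tfrac{1}{2}(dH\otimes dH)^{-}.$$
Since $B^{+}=-\Ric-kg$, the eigenvalues of $\Ric$ have modulus at most $|B|+|k|$.

\begin{lem}
We have $|\nabla v|^{2}\leq 4vh|B|^{2}$ and
\begin{equation}\label{eq:boch}
\Delta v=2h|B|^{2}-\left(\tfrac{1}{2}R+(n+2)k\right)v-2h\langle\nabla H,\nabla R\rangle.
\end{equation}
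\end{lem}

To prove this, write $w=|\nabla H|^{2}$ and $S=(\nabla^{2}H)^{-}$. Then
$$h^{-1}\Delta v=\Delta w+\langle\nabla H,\nabla w\rangle+\tfrac{1}{4}w^{2}+\tfrac{1}{2}w\Delta H.$$
By the usual Bochner formula and (\ref{eq:pot}),
$$\Delta w=2|B^{+}|^{2}+2|S|^{2}-2\langle\nabla H,\nabla R\rangle-2B^{+}(\nabla H,\nabla H)-2kw,$$
while $\langle\nabla H,\nabla w\rangle=2(B^{+}+S)(\nabla H,\nabla H)$. The two terms $B^{+}(\nabla H,\nabla H)$ cancel. The tensor $(dH\otimes dH)^{-}=\frac{1}{2}(dH\otimes dH-JdH\otimes JdH)$ has squared norm $w^{2}/2$, so
$$2|S|^{2}+2S(\nabla H,\nabla H)+\tfrac{1}{4}w^{2}=2|B^{-}|^{2}.$$
This gives (\ref{eq:boch}). The same tensor maps $\nabla H$ to $\frac{1}{2}w\nabla H$. Hence $\nabla v=2hB(\nabla H)$, which gives the first assertion.

\medskip

Multiplying $v$ by a bounded function of $H$ produces a strictly positive term. Put
$$\psi=(1-H)^{-1},\qquad q=e^{\psi}v,$$
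so that $v\leq q\leq ev$.

\begin{lem}
Where $q>0$ we have
\begin{equation}\label{eq:q}
\Delta q\geq c\,h^{-1/2}q^{2}-C\Lambda q-C\sqrt{qh}\,|\nabla R|.
\end{equation}
\end{lem}

Indeed, let $\Theta=C\Lambda+2\sqrt{h/v}\,|\nabla R|$. The two parts of Lemma 1 give
$$\Delta\log v\geq-\tfrac{1}{2}|\nabla\log v|^{2}-\Theta\geq-|\nabla\log q|^{2}-\psi^{4}w-\Theta,$$
since $\nabla\psi=\psi^{2}\nabla H$. Also $\Delta\psi\geq 2\psi^{3}w-C\Lambda$. As $\psi\leq 1$, we obtain
$$q^{-1}\Delta q=\Delta\log q+|\nabla\log q|^{2}\geq\psi^{3}w-\Theta-C\Lambda.$$
Finally $w=v/h$, and $\psi^{3}h^{-1/2}=(1-H)^{-3}e^{-H/4}$ has a positive lower bound for $H\leq 0$.

\subsection{Conformal change}

Set $\epsilon_{n}=1/(32n^{2})$.

\begin{prop}
Suppose that $R$ is constant, and that $V>0$ is a number with $v\leq V$ and $\Lambda\leq V$. Let $\tau$ be $0$ or $1$ and put
$$f=-\frac{\tau H}{4}-\frac{\epsilon_{n}v}{V}.$$
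Then the metric $e^{2f}g$, with the measure $e^{2f}d\Vol_{g}$, has weighted Laplacian $e^{-2f}\Delta$ and satisfies $\Ric_{2n+1}\geq-CVh^{-1}g$.
\end{prop}

The statement about the Laplacian holds because the Dirichlet integral is unchanged. Write $m=2n-2$. The Ricci tensor of $e^{2f}g$ is
$$\Ric-m(\nabla^{2}f-df\otimes df)-(\Delta f+m|\nabla f|^{2})g.$$
Our measure corresponds to $W=mf$, whose Hessian in the new metric is $m(\nabla^{2}f-2df\otimes df+|\nabla f|^{2}g)$. Therefore
$$\Ric_{2n+1}=\Ric-(\Delta f)g-m(m+1)\,df\otimes df,$$
which is the formula of \cite{St}. By Lemma 1,
$$-\Delta f\geq\frac{2\epsilon_{n}h|B|^{2}}{V}-C\Lambda,\qquad
|\nabla f|^{2}\leq\frac{V}{8h}+\frac{8\epsilon_{n}^{2}h|B|^{2}}{V}.$$
Since $8m(m+1)\epsilon_{n}\leq 1$ and $h\leq 1$, we get
$$\Ric_{2n+1}\geq\left(\frac{\epsilon_{n}h|B|^{2}}{V}-|B|-\frac{CV}{h}\right)g.$$
The sum of the first two terms in the bracket is at least $-V/(4\epsilon_{n}h)$, and the Proposition follows.

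\section{Geometric estimates}

In both Theorem 1 and Theorem 2, the first statement amounts to a bound $v\leq C\Lambda$. The second then follows from Proposition 1, with $\tau=1$, $V=C\Lambda$ and $\chi=\exp(-2\epsilon_{n}v/V)$. So our task is to bound $q$.

\subsection{Compact manifolds}

Let $h$ be a weight. In the notation of Definition 1, $v$ is locally bounded by a multiple of $h(1+\sum|f_{j}|^{-2})$. This tends to zero on the zero set of $h$, because $\mu_{j}>2$. So, unless $q$ vanishes identically, it has a positive maximum at a point where $h>0$. There (\ref{eq:q}) gives $q\leq C\Lambda$.

The function $H$ has bounded gradient with respect to $\tg$, and it is proper on $\{h>0\}$. Hence $\tg$ is complete, and Theorem 1 is proved.

\subsection{The local estimate}

We now need a cut-off function, and thus a bound on the Laplacian of a distance function. Proposition 1 provides a bound which deteriorates like $h^{-1/2}$ where $h$ is small. This is exactly the factor gained in (\ref{eq:q}).

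In this subsection write $\Lambda_{0}=|R|+|k|$. Let $d=2r-\dist(x_{0},\cdot)$ and let $p$ be a point where $d^{2}q$ is maximal. We may assume that this maximum is positive, and we call it $D^{2}$. Multiply the metric by $q(p)$. In the new metric $q(p)=1$, we have $q\leq 4$ on $B(p,D/2)$, and $\Lambda_{0}$ is replaced by a number $\Lambda'$, equal to $\Lambda_{0}$ divided by the original value of $q(p)$.

We claim that there is a $D_{0}\geq 8$, depending only on $n$, such that
\begin{equation}\label{eq:alt}
D\leq D_{0}\qquad\mbox{or}\qquad\Lambda'\geq D_{0}^{-1}.
\end{equation}
In the original metric this gives $d^{2}q\leq D_{0}^{2}+4r^{2}D_{0}\Lambda_{0}$ everywhere, which proves Theorem 2.

To establish the claim, suppose that $D\geq 8$ and $\Lambda'\leq 1$. Apply Proposition 1 on $B(p,D/2)$ with $\tau=0$ and $V=4$. We get a metric $g'$, with $g/4\leq g'\leq g$ and $\Ric_{2n+1}\geq-Ch^{-1}g'$. Let $\Delta'$ be its weighted Laplacian, let $t$ be the $g'$-distance from $p$, and put $a=D/8$. The set $\{t\leq a\}$ lies in the closure of $B(p,D/4)$, so it is compact.

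Let $\eta=1-t^{2}/a^{2}$, and let $z$ be a maximum point of $\eta^{2}q$ on this set. The maximum is at least $1$, so $q(z)\geq 1$ and $\eta(z)\geq 1/2$. Write $\ell=\sqrt{h(z)}\leq 1$.

We may treat $t^{2}$ as smooth at $z$, by Calabi's device of moving the base point slightly along a minimal geodesic from $p$ to $z$. Since $|\nabla\sqrt{h}|\leq 1/2$, we have $\sqrt{h}\geq\ell/2$ on the final segment of this geodesic of $g'$-length $\min(t(z),\ell/2)$. On that segment the Riccati inequality reads
$$\frac{d}{dt}\Delta't\leq-\frac{(\Delta't)^{2}}{2n}+\frac{C}{\ell^{2}}.$$
Whatever the value at the start of the segment, this implies $\Delta't\leq C(t^{-1}+\ell^{-1})$ at $z$. Hence $\Delta t^{2}\leq C(1+t/\ell)$ at $z$, an inequality which also holds if $z=p$. Thus
$$\Delta\eta\geq-\frac{C}{a\ell},\qquad|\nabla\eta|\leq\frac{C}{a}$$
at $z$. There $\nabla\log q=-2\nabla\log\eta$, so (\ref{eq:q}) yields
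$$0\geq\Delta\log(\eta^{2}q)\geq\frac{c}{\ell}-C\Lambda'-\frac{C}{a\ell}.$$
Multiplying by $\ell$ we get $c\leq C\Lambda'+C/a$, which proves (\ref{eq:alt}).

\medskip

For Corollary 2, the Theorem gives $|\nabla\sqrt{h}|(x)\leq Cr^{-1}\sup_{B(x,2r)}\sqrt{h}$, and this tends to zero as $r\rightarrow\infty$. So $H$ is constant, and $\Ric=0$ by (\ref{eq:pot}).

For Corollary 1, apply the Theorem on $B(x,r/2)$. After normalisation $h(x)\geq e^{-M/2}$. So $h$ is bounded below on a ball of definite radius about $x$, and there $g$ and $\tg$ are uniformly equivalent. The Bishop--Gromov inequality for $\tg$ shows that a smaller ball of definite radius is covered by a bounded number of $\epsilon$-balls, for each $\epsilon>0$. This holds at every point, so the diameter bound gives a bound on $N(\epsilon)$ for each $\epsilon$, as required.

\subsection{Volume and covering numbers}

We prove Theorem 3 by counting sections, in the manner of Siegel's bound for the dimension of a space of automorphic forms. Let $\pi(b)$ be the dimension of $H^{0}(K_{X}\otimes L^{b})$. By Kodaira vanishing, for $b\geq 1$ this is a polynomial in $b$ with leading term $(L^{n})b^{n}/n!$.

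First we bound $R$. Let $s$ be the given section of $K_{X}^{-1}\otimes L^{a}$. At a maximum of $|s|$, equation (\ref{eq:pot}) gives $R\geq-2na$. Some $\pi(b)$ with $1\leq b\leq n+1$ is nonzero, and the same argument for a section of $K_{X}\otimes L^{b}$ gives $R\leq 2n(n+1)$.

Now let $b\geq 1$ be arbitrary and let $s'$ be a nonzero section of $K_{X}\otimes L^{b}$. Apply Theorem 1 to the weight proportional to $|s|^{4}|s'|^{3}$. It shows that $s'$ has no zeros within distance $c_{1}(a+b)^{-1/2}$ of a maximum point of the weight, where $c_{1}=c_{1}(n)$. So if $r\leq c_{1}(a+b)^{-1/2}$, the section $s'$ cannot vanish at all the centres of a cover by $r$-balls. Therefore
$$\pi(b)\leq N(r)\qquad\mbox{whenever }r\leq c_{1}(a+b)^{-1/2}.$$

Let $j$ be the integer part of $c_{1}^{2}r^{-2}/(n+2)$. If $r\leq ca^{-1/2}$, with $c$ small, then $j\geq a$, and the inequality applies to $b=j,2j,\dots,(n+1)j$. Taking the $n$-th difference,
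$$j^{n}(L^{n})=\sum_{i=0}^{n}(-1)^{n-i}\binom{n}{i}\pi\big((i+1)j\big)\leq 2^{n}N(r).$$
The volume is a dimensional multiple of $(L^{n})$ and $j$ is comparable to $r^{-2}$, so this proves Theorem 3.

\section{Convergence of toric metrics}

The proof of Theorem 4 compares two growth rates. If the $u^{(\alpha)}$ diverge, they stay bounded on one side of a wall in $P$ and tend to infinity on the other. Precompactness forces them to grow more slowly than any multiple of the logarithm of the distance to the wall. The equation forces at least logarithmic growth.

We usually omit the index $\alpha$, which is taken to be large. Constants may now depend on the limiting data, but never on $\alpha$. We write $|T|$ for the Lebesgue measure of a set $T$.

\subsection{Weights on the polytope}

Let $\lambda_{E}$ be the defining functions of the facets, and let $F=-\log\det(u_{ij})$. We use the following standard consequences of the boundary conditions (see \cite{D2}, \cite{Ap}).
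\begin{itemize}
\item The functions $u^{ij}$ and $F-\sum\log\lambda_{E}$ are smooth on $\oP$, and $|\nabla\lambda_{E}|^{2}=O(\lambda_{E})$ in the Riemannian norm.
\item The derivative $\xi=Du$ is a diffeomorphism from $P$ to $\bR^{n}$.
\item For smooth functions $f$ on $\oP$,
\begin{equation}\label{eq:parts}
L_{A,\sigma}f=\int_{P}u^{ij}f_{ij}\,d\mu.
\end{equation}
\end{itemize}

The K\"ahler metric $u_{ij}dx^{i}dx^{j}+u^{ij}d\theta_{i}d\theta_{j}$ on $P\times\bR^{n}$ has holomorphic coordinates $\xi_{j}+i\theta_{j}$. With our conventions $R=A$, and $F$ is a Ricci potential of level $0$. On functions of $x$,
$$\Delta f=u^{ij}f_{ij}+\langle\nabla F,\nabla f\rangle=u_{ij}\frac{\partial^{2}f}{\partial\xi_{i}\partial\xi_{j}}.$$
For $y\in P$ put
$$D_{y}(x)=u(y)-u(x)-Du(x)\cdot(y-x)\geq 0.$$
As a function of $\xi$ this is the Legendre transform of $u$ plus an affine function. So $\Delta D_{y}=n$, and $F-kD_{y}$ is a Ricci potential of level $k/2$. The function $D_{y}+\sum\lambda_{E}(y)\log\lambda_{E}$ is smooth on $\oP$.

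We need the gradient estimate in this setting, where $R$ is not constant.

\begin{lem}
Suppose that $k\lambda_{E}(y)>1$ for all $E$, and let $H=F-kD_{y}-\max(F-kD_{y})$. Then $v\leq C$ and $h\,(u^{ij})\leq C$, where $C$ depends on $k$ but not on $y$.
\end{lem}

The function $h$ is a smooth positive multiple of $\prod\lambda_{E}^{(1+k\lambda_{E}(y))/2}$, so $h$ and $v$ tend to zero on $\partial P$. For a Euclidean unit vector $e$, put $z=e\cdot(x-y)$ and $m=|\nabla z|^{2}=u^{ij}e_{i}e_{j}$. Let $Z$ be the supremum of $hm$, over $P$ and all $e$, and let $V=\max(1,\sup q)$. Then $h|\nabla R|^{2}\leq CZ$.

The field $J\nabla z$ is Killing, so $\Delta m=2|\nabla^{2}z|^{2}-2\Ric(\nabla z,\nabla z)$. The Hessian of $z$ is $J$-invariant, so its eigenvalues occur in pairs and $|\nabla m|^{2}\leq 2m|\nabla^{2}z|^{2}$. Hence
$$\Delta\log(hm)\geq-2|B|-C.$$
Next, $\Delta z=\langle\nabla F,\nabla z\rangle=\langle\nabla H,\nabla z\rangle+kz$, so
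$$\Delta z^{2}\geq m-z^{2}|\nabla H|^{2}\geq m-CV/h.$$
Combining these with (\ref{eq:boch}), at a maximum of $\log(hm)+z^{2}+v/V$ we have
$$0\geq m+\frac{2h|B|^{2}}{V}-2|B|-\frac{CV}{h}-C\sqrt{Z}\geq m-\frac{CV}{h}-C\sqrt{Z}.$$
Since $z^{2}+v/V$ is bounded, it follows that $Z\leq C(V+\sqrt{Z})$, and so $Z\leq CV$. If $V>1$, then (\ref{eq:q}) at a maximum of $q$ gives $cV^{2}\leq CV+C\sqrt{VZ}\leq CV$. Thus $V$ and $Z$ are bounded.

\subsection{The determinant and sections}

For $y\in P$ define the symmetric convex body
$$T_{y}=\{z:\ y\pm z\in\oP,\ \ u(y+z)+u(y-z)-2u(y)\leq 1\}.$$
Below, $\Omega$ denotes a convex open set with compact closure in the limiting polytope. The first item of the next Lemma is from \cite{D2}. The third is a variant of the maximum principle arguments in \cite{D2}, \cite{D3} and \cite{CC}.

\begin{lem}
\begin{enumerate}
\item $F\leq C$ on $P$.
\item For each $y\in P$ there is an $x$ with $D_{y}(x)\leq 1$ and $F(x)\geq 2\log|T_{y}|-C$.
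\item There is a $C_{\Omega}$ such that $F\geq 2\log|T_{y}|-C_{\Omega}(1+D_{y})$ on $P$, for all $y\in\Omega$.
\end{enumerate}
\end{lem}

For the first item, note that $u^{ij}F_{ij}=-A-|\nabla F|^{2}$. Take a small fixed $\epsilon>0$. At a maximum of $F+\epsilon|x|^{2}$ we get
$$A\geq u^{ij}(2\epsilon\delta_{ij}-4\epsilon^{2}x_{i}x_{j})\geq\epsilon ne^{F/n},$$
which bounds the maximum.

For the other items we may assume that $u(y)=0$ and $Du(y)=0$. The quantity $F-2\log|T_{y}|$ is unchanged by linear changes of coordinates. So by John's theorem we may assume that $T_{y}$ lies between the balls of radii $1$ and $\sqrt{n}$. Then $0\leq u\leq 1$ on the unit ball about $y$, and $|Du|\leq 2$ on the ball of radius $1/2$. On the smaller ball $D_{y}\leq 1$, and the mean value of $\det(u_{ij})$ is at most $4^{n}$. This proves the second item.

In the same coordinates $D_{y}=\sup_{x'}\big(\xi\cdot(x'-y)-u(x')\big)\geq|\xi|-1$. So $\beta=\sqrt{1+|\xi|^{2}}$ satisfies $\beta\leq D_{y}+2$. Fix $k_{0}\geq 2$ with $(k_{0}-1)\lambda_{E}>1$ on $\Omega$, for all $E$. Then
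$$G=F+k_{0}D_{y}-\beta$$
tends to $+\infty$ on $\partial P$. At its minimum $\Delta\beta\leq nk_{0}-A$. The Hessian of $\beta$ in $\xi$ is positive, with determinant $\beta^{-n-2}$, so the arithmetic-geometric mean inequality gives $e^{-F}\beta^{-n-2}\leq C$ at this point. Thus
$$\min G\geq\inf_{s\geq 0}\big((k_{0}-1)s-(n+2)\log(s+2)\big)-C,$$
which proves the third item.

\medskip

We deduce that the slope of $u$ changes by a definite amount across any section of height $1$. We use the centred sections of Caffarelli \cite{Ca}.

\begin{lem}
There are $\eta\in(0,1)$ and $c,C>0$, depending on $\Omega$, with the following property. For each $y\in\Omega$ there is an affine function $\ell$ such that the sets
$$\Sigma=\{x\in P:u(x)<\ell(x)\},\qquad\Sigma'=y+(1-\eta)(\Sigma-y)$$
satisfy:
\begin{enumerate}
\item $\Sigma$ has centre of mass $y$, $\ell(y)=u(y)+1$, and $\ell\leq u+n+1$ on $P$;
\item if $x\in\Sigma'$, then $y\in x+CT_{x}$ and $|T_{x}|\leq C|\Sigma|$;
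\item if $e$ is a unit vector and $|e\cdot(x-y)|\leq b$ on $\Sigma$, then $|e\cdot Du|\geq c/b$ on a subset of $\Sigma'$ of measure at least $c|\Sigma|$.
\end{enumerate}
\end{lem}

Among affine functions with $\ell(y)=u(y)+1$, choose one which minimises $\int_{P}\max(\ell-u,0)\,d\mu$. This integral is a proper $C^{1}$ function of the slope, and the vanishing of its derivative says that $y$ is the centre of mass of $\Sigma$. By a standard property of convex bodies,
\begin{equation}\label{eq:centre}
-(\Sigma-y)\subset n(\Sigma-y).
\end{equation}
Write $\tu=u-\ell$. Since $\tu(y)=-1$, convexity and (\ref{eq:centre}) give $\tu\geq-(n+1)$. This is the first item.

The second item holds for any $\eta$, with $C$ depending on $\eta$. If $x\in\Sigma'$ then $x\pm\frac{\eta}{n}(\Sigma-y)\subset\Sigma$. As $-(n+1)\leq\tu\leq 0$ on $\Sigma$, convexity shows that $T_{x}$ contains $\frac{\eta}{2n(n+1)}(\Sigma-y)$. So $y\in x+CT_{x}$. For $x=y$ the same argument gives $|T_{y}|\geq c|\Sigma|$, with $c$ independent of $\eta$. In the other direction, $\tu(x)\leq-\eta$, so for $z\in T_{x}$ we have
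$$\tu(x+\eta z)+\tu(x-\eta z)\leq 2\tu(x)+\eta<0.$$
One of the points $x\pm\eta z$ therefore lies in $\Sigma$. Thus $\eta T_{x}\subset\Sigma-\Sigma\subset(n+1)(\Sigma-y)$, which bounds $|T_{x}|$.

For the third item let
$$\Gamma=\{\zeta:\ |\zeta\cdot(x-y)|\leq\tfrac{1}{2}\mbox{ for all }x\in\Sigma\}.$$
By John's theorem $|\Gamma|\geq c/|\Sigma|$. For $\zeta\in\Gamma$, let $x(\zeta)$ be the point where $D\tu=\zeta$. It minimises the convex function $\tu(x)-\zeta\cdot(x-y)$, which equals $-1$ at $y$ and is at least $-1/2$ on $P\cap\partial\Sigma$. So $x(\zeta)\in\Sigma$, and $D_{y}(x(\zeta))\leq n+1$. By Lemma 4, $\det(u_{ij})\leq C|\Sigma|^{-2}$ at $x(\zeta)$.

The body $\Gamma$ contains $\pm e/(2b)$, so its slices perpendicular to $e$ have area at most $nb|\Gamma|$. Hence $|e\cdot(D\ell+\zeta)|\geq 1/(4nb)$ on at least half of $\Gamma$. The corresponding points $x(\zeta)$ fill a subset of $\Sigma$ of measure at least $c|\Sigma|^{2}|\Gamma|\geq c'|\Sigma|$. We choose $\eta$ so that $|\Sigma\setminus\Sigma'|\leq c'|\Sigma|/2$, and the proof is complete.

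\subsection{Consequences of precompactness}

From now on we assume the hypothesis of Theorem 4.

\begin{lem}
Given $\Omega$ and $\epsilon\in(0,1]$, there are $N$ and $C$ such that for each $\alpha$ we can find affine functions $\ell_{1},\dots,\ell_{N}\leq u$ with
$$u(y)\leq\max_{i}\ell_{i}(y)+C+\epsilon\log\frac{1}{|T_{y}|}\qquad\mbox{for all }y\in\Omega.$$
\end{lem}

Fix $k\geq 2/\epsilon$ with $k\lambda_{E}>1$ on $\Omega$. The functions $\sqrt{h}$ of Lemma 3, for $y\in\Omega$, have maximum $1$ and a common Lipschitz constant. By precompactness there are points $p_{1},\dots,p_{N}\in P$, with $N$ independent of $\alpha$, such that each of these functions is at least $1/2$ at some $p_{i}$. For that $i$, the second item of Lemma 4 gives
$$F(p_{i})-kD_{y}(p_{i})\geq\max(F-kD_{y})-4\log 2\geq 2\log|T_{y}|-C.$$
Now $F(p_{i})\leq C$, and $D_{y}(p_{i})=u(y)-\ell_{i}(y)$, where $\ell_{i}$ is the tangent plane of $u$ at $p_{i}$. Since $|T_{y}|$ is bounded above, the Lemma follows.

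\begin{lem}
Let $U\subset P$ be open and let $d$ be the Euclidean distance to $\partial U$. Suppose that $0\leq u(y)\leq C_{0}+\epsilon\log(1/|T_{y}|)$ on $U$, where $\epsilon\leq 1$. Then $u\leq C_{1}+2n\epsilon\log(1/d)$ on $U$, where $C_{1}$ depends on $C_{0}$ but not on $U$.
\end{lem}

Let $M$ be the maximum of $u$ on the ball of radius $d(y)/2$ about $y$. By convexity $T_{y}$ contains the ball of radius $d(y)/(2+4M)$, so
\begin{equation}\label{eq:log}
u(y)\leq C+n\epsilon\log\frac{1+M}{d(y)}.
\end{equation}
At a maximum point of $d\cdot u$ we have $M\leq 2u(y)$, and then (\ref{eq:log}) bounds $d\cdot u$. Hence $M\leq C/d(y)$ at every point, and we substitute this into (\ref{eq:log}).

\medskip

We can now normalise our sequence. Fix $\Omega$ and apply Lemma 6 with $\epsilon=1$. One of the convex sets $\Omega\cap\{\ell_{j}=\max_{i}\ell_{i}\}$ has measure at least $|\Omega|/N$. Along a subsequence it therefore contains a fixed ball. We subtract this $\ell_{j}$ from $u$. Then $u\geq 0$ on $P$, and by Lemma 7 the $u^{(\alpha)}$ are uniformly bounded on a smaller open ball $B_{0}\subset\Omega$. We keep this normalisation in the next two results.

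\begin{lem}
Let $\Omega'\supset\Omega$ be a convex open set with compact closure in the limiting polytope, and let $\epsilon\in(0,1]$. After passing to a subsequence, there is a finite, possibly empty, set of affine functions $m_{i}$ with unit gradients such that the following hold.
\begin{enumerate}
\item If $x^{(\alpha)}\in P^{(\alpha)}$ and $u^{(\alpha)}(x^{(\alpha)})$ is bounded, then $\limsup m_{i}(x^{(\alpha)})\leq 0$ for each $i$.
\item Let $Q=\Omega'\cap\bigcap_{i}\{m_{i}<0\}$, and let $Q(t)$ be the set of points of $Q$ at Euclidean distance at least $t$ from $\partial Q$. There is a $C$ such that, for each $t\in(0,1)$,
$$u^{(\alpha)}\leq C+2n\epsilon\log(1/t)\quad\mbox{on }Q(t)$$
once $\alpha$ is large enough.
\end{enumerate}
\end{lem}

Take the functions $\ell_{i}$ of Lemma 6 for $\Omega'$ and $\epsilon$. Along a subsequence, each $\ell_{i}$ is either bounded, or else is a multiple, by factors tending to $+\infty$, of a sequence converging to a nonzero affine function $m_{i}$. The first item holds because $\ell_{i}\leq u$. It implies that $m_{i}<0$ on $B_{0}$. So we can discard those $m_{i}$ which are constant, and normalise the others. For large $\alpha$ the unbounded $\ell_{i}$ are negative on $Q(t/2)$, while the bound on the remaining ones does not involve $t$. Lemma 7, applied to the interior of $Q(t/2)$, gives the second item.

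\subsection{Nonexistence of walls}

\begin{prop}
A subsequence of the $u^{(\alpha)}$ is uniformly bounded on compact subsets of $\Omega$.
\end{prop}

Apply Lemma 8 with $\Omega'=\Omega$ and $\epsilon=1$. The resulting set $Q$ contains $B_{0}$, and we have to show that $Q=\Omega$. If not, $\Omega$ contains a point in the interior of a facet of $\bigcap\{m_{i}<0\}$. Choose orthonormal coordinates $(x_{1},x')$ centred at this point, so that one of the $m_{i}$ is $-x_{1}$. For some $\varrho>0$, the set $Q$ contains the half-ball $\{x_{1}>0,\ |x|<4\varrho\}$. For $0<t<\varrho$ put
$$Y_{t}=\{y:\ t<y_{1}<\varrho,\ |y'|<\varrho\}.$$

Let $\eta$ be the constant of Lemma 5 for $\Omega$. Choose $\Omega'$ so large that it contains a fixed neighbourhood of $\eta\Omega+(1-\eta)P^{(\alpha)}$, for all large $\alpha$. Apply Lemma 8 again, with this $\Omega'$ and a small $\epsilon$ to be chosen. We obtain functions $m_{i}'$, a set $Q'$ and a constant which we call $C_{\epsilon}$. The sequence is bounded at each point of $Q$, so $m_{i}'\leq 0$ on $Q$. Hence $m_{i}'(y)\leq-y_{1}$ for $y\in Y_{t}$.

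Fix a small $t$, and consider the sections $\Sigma=\{u<\ell\}$ of Lemma 5 for $y\in Y_{t}$. We have $\ell(y)\geq 1$, and $\ell\leq u+n+1$ is bounded above on the ball of radius $t/2$ about $y$. So $\ell$ is bounded on $P$, and $u$ is bounded on $\Sigma$, uniformly in $y$ and $\alpha$. By the first item of Lemma 8, for large $\alpha$ we have
$$x_{1}\geq-t,\qquad m_{i}'\leq\eta t/2$$
on all these sections. The first inequality and (\ref{eq:centre}) give $|x_{1}-y_{1}|\leq 2ny_{1}$ on $\Sigma$. The second gives $m_{i}'\leq-\eta t/2$ on $\Sigma'$. So $\Sigma'$ lies in the convex set $K=Q'(\eta t/2)$.

The second and third items of Lemma 5 now show that, for each $y\in Y_{t}$,
$$\frac{c}{y_{1}}\leq\int_{\{x\in K:\ y\in x+CT_{x}\}}\left|\frac{\partial u}{\partial x_{1}}\right|\frac{d\mu(x)}{|T_{x}|}.$$
Integrate over $Y_{t}$ and exchange the order of integration. The factor $|T_{x}|$ cancels, leaving
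$$c\,\varrho^{n-1}\log\frac{\varrho}{t}\leq\int_{K}\left|\frac{\partial u}{\partial x_{1}}\right|d\mu.$$
The variation of a nonnegative convex function on an interval is at most twice its maximum. So the right hand side is at most $C\max_{K}u$, and Lemma 8 gives
$$c\,\varrho^{n-1}\log\frac{\varrho}{t}\leq C\left(C_{\epsilon}+2n\epsilon\log\frac{2}{\eta t}\right).$$
Here $c,C,\varrho$ and $\eta$ are independent of $\epsilon$ and $t$, and $C_{\epsilon}$ is independent of $t$. We choose $\epsilon$ with $2nC\epsilon<c\varrho^{n-1}$ and let $t$ tend to zero, to reach a contradiction.

\subsection{Stability of the limit}

We can now finish the proof of Theorem 4. Let $f$ be a smooth convex function on the limiting polytope $\oP$, with $f\geq f(p_{0})=0$. Put $P_{\tau}=p_{0}+(1-\tau)(\oP-p_{0})$. Since $f$ increases along rays from $p_{0}$, its integral over $P\setminus P_{\tau}$ is at most $C\tau\int_{\partial P}f\,d\sigma$. So for a small fixed $\tau$ we have
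\begin{equation}\label{eq:layer}
\int_{\partial P}f\,d\sigma\leq 2L_{A,\sigma}f+C\int_{P_{\tau}}f\,d\mu.
\end{equation}

Choose convex open sets with $P_{\tau}\subset\Omega_{0}\Subset\Omega\Subset P$. By Proposition 2 we may assume that $u$ and $Du$ are uniformly bounded on $\Omega_{0}$. Take $y=p_{0}$. Then $|T_{y}|$ is bounded below and $D_{y}$ is bounded on $\Omega_{0}$, so Lemma 4 gives $F\geq-C$ on $\Omega_{0}$. Fix $k$ as in Lemma 3. Since $F-kD_{y}\leq C$ everywhere, the function $h$ of that Lemma is bounded below on $\Omega_{0}$. Hence $(u^{ij})\leq C$ on $\Omega_{0}$. Its determinant $e^{F}$ is bounded below, so also $(u^{ij})\geq c$ there.

Extend $f$ smoothly to $\bR^{n}$. For $\epsilon>0$, the function $f+\epsilon|x|^{2}$ is convex near $\oP$. Apply (\ref{eq:parts}) to it, and let $\alpha\rightarrow\infty$ and then $\epsilon\rightarrow 0$. We get
$$L_{A,\sigma}f\geq c\int_{\Omega_{0}}|D^{2}f|\,d\mu.$$
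By the Poincar\'e inequality, there is an affine function $\ell$ such that the $L^{1}$ norm of $f-\ell$ on $\Omega_{0}$ is at most $CL_{A,\sigma}f$. By convexity, a bound of the same form holds for the value and the derivative of $f-\ell$ at $p_{0}$. Since $f$ and $Df$ vanish at $p_{0}$, this bounds $\ell$. Thus $\int_{P_{\tau}}f\,d\mu\leq CL_{A,\sigma}f$, and (\ref{eq:layer}) shows that the data are uniformly stable.

\medskip

It remains to deduce Corollary 3. By Calabi's theorem on isometry groups we may assume that the metrics are torus invariant. They then correspond to solutions for a convergent sequence of data, with each $A^{(\alpha)}$ affine. Suppose that a subsequence has a compact Gromov--Hausdorff limit. The moment map does not increase distances, so Theorem 4 applies and the limiting Delzant polytope is uniformly stable.

A uniformly stable Delzant polytope, with $A$ affine, admits a solution. This follows from the work of Chen and Cheng, and of He; see \cite{Le}, Proposition 3.4, or \cite{Ap}. By the openness theorem of LeBrun and Simanca \cite{LS}, nearby classes contain extremal metrics which converge smoothly to this one. By uniqueness \cite{Gu}, these agree with the $g^{(\alpha)}$ up to automorphisms.

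\end{document}
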